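# K-motives are kgl-modules, integrally

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garkusha and Panin constructed a category of K-motives over a perfect field and showed that the K-motive of the point represents algebraic K-theory. We determine the whole stable category: it is the category of modules over the effective K-theory spectrum kgl. No prime is inverted, and resolution of singularities is not used. The result holds over every field, every regular scheme over a field, every smooth scheme over a ring of integers, and every ℚ-scheme. Part of the proof also removes the inversion of the characteristic from the comparison of Voevodsky's motives with modules over motivic cohomology.

## 1. Introduction

Base schemes are noetherian of finite Krull dimension. We write $\mathrm{Sm}_S$ for the smooth separated $S$-schemes of finite type, and $\mathrm{SH}(S)$ for the ∞-category of motivic spectra.

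### 1.1. Previous results

For a perfect field $k$, Garkusha and Panin [GP1] constructed the triangulated category $DK^{\rm eff}_-(k)$ and proved
$$\mathrm{Hom}_{DK^{\rm eff}_-(k)}(M_{\mathbb K}(X)[n],M_{\mathbb K}(pt))\cong K_n(X).\tag{1.1}$$
The strongest later results known to me are the following.

* Over a perfect field, the K-motive of the point yields the effective cover $\mathrm{kgl}$ of $\mathrm{KGL}$ [GP2]; see also [G2].
* Over a field, categories of motives built from correspondences are categories of modules over ring spectra *after inverting the exponential characteristic* $e$. For Voevodsky's category this is due to Röndigs–Østvær [RØ] and Hoyois–Kelly–Østvær [HKØ]. The general form is due to Garkusha [G1] and Elmanto–Kolderup [EKo]. Extensions to regular schemes over a field, still with $e$ inverted, are in [CD2, EKo].
* For motivic spectra with finite flat transfers over a perfect field, $\mathrm{SH}^{\rm flf}(k)[1/e]\simeq\mathrm{Mod}_{\mathrm{kgl}[1/e]}$ [B1, Cor. 4.3]. Integrally, $\mathrm{kgl}\otimes\Sigma^\infty Y_+$ is described by correspondences when it is dualizable, for instance when $Y$ is proper [HJNTY].
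* Over an arbitrary base, Zhang [Z] identifies Voevodsky's motives with modules over the zeroth slice of the sphere, after inverting *all* residue characteristics.

### 1.2. New results

In §2 we define the stable category of K-motives $DK(S)$ and the K-motives $M(X)\in DK(S)$ over any base.

Call a point $s\in S$ **good** if there is a noetherian local ring $\Lambda$ with perfect residue field and a local homomorphism $\Lambda\to\mathcal O_{S,s}$ that is ind-smooth, meaning a filtered colimit of smooth algebras. Call $S$ good if all its points are.

Points with perfect residue field are good, and a scheme smooth over a good scheme is good. By Popescu's theorem, regular schemes over a field are good. Thus the good schemes include:

* all fields, perfect or not, and all regular schemes over a field;
* all ℚ-schemes, possibly singular or nonreduced;
* all smooth schemes over the ring of integers of a number field or a $p$-adic field;
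* all varieties with isolated singularities over a perfect field.

**Theorem A.** *For every base $S$ there is a symmetric monoidal functor, compatible with pullback,*
$$\mathrm{Mod}_{\mathrm{kgl}_S}(\mathrm{SH}(S))\longrightarrow DK(S),\qquad \mathrm{kgl}_S\otimes\Sigma^\infty X_+\longmapsto M(X).$$
*It is an equivalence if $S$ is good. In general, it is an equivalence after inverting the residue characteristics of the points that are not good.*

For a scheme $W$, put $F^dKH(W)=\mathrm{map}_{\mathrm{SH}(W)}(\mathbf 1,\Sigma^{2d,d}\mathrm{kgl}_W)$. This is the slice filtration on homotopy K-theory, and $F^0KH=KH$ (see §2.3).

**Corollary B.** *Let $S$ be good and let $X,Y\in\mathrm{Sm}_S$, with $Y$ of pure relative dimension $d$. Let $\bar Y$ be any proper $S$-scheme, possibly singular, containing $Y$ as an open subscheme with complement $\partial Y$. For all $n\in\mathbb Z$,*
$$\begin{aligned}\mathrm{Hom}_{DK(S)}(M(X)[n],M(Y))&\cong[\Sigma^n\Sigma^\infty X_+,\ \mathrm{kgl}_S\otimes\Sigma^\infty Y_+]\\&\cong\pi_n\,\mathrm{fib}\big(F^dKH(X\times_S\bar Y)\to F^dKH(X\times_S\partial Y)\big).\end{aligned}$$
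*If $S$ is the spectrum of a perfect field $k$, this group is also $\mathrm{Hom}_{DK^{\rm eff}_-(k)}(M_{\mathbb K}(X)[n],M_{\mathbb K}(Y))$.*

Formula (1.1) is the case $Y=S=\mathrm{Spec}\,k$.

The first half of the proof works over every base and for other kinds of transfers.

**Theorem C.** *Let $S$ be any base. Let $D$ be $DK$, $\mathrm{SH}^{\rm flf}$, or Voevodsky's stable category $DM(-,\mathbb Z)$, and let $\gamma_*:D(S)\to\mathrm{SH}(S)$ forget transfers. Then*
$$D(S)\simeq\mathrm{Mod}_{\gamma_*\mathbf 1}(\mathrm{SH}(S))$$
*as symmetric monoidal ∞-categories. In particular, $DM(k,\mathbb Z)\simeq\mathrm{Mod}_{H\mathbb Z}(\mathrm{SH}(k))$ for every field $k$, and $\mathrm{SH}^{\rm flf}(k)\simeq\mathrm{Mod}_{\rm kgl}(\mathrm{SH}(k))$ for every perfect field $k$.*

I do not know whether the remaining inversion in Theorem A, at points that are not good, can be removed.

### 1.3. Method and credit

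Earlier proofs invert $e$ so that $\mathrm{SH}(k)$ is generated by dualizable objects. We use open subschemes of projective spaces as generators instead. Forgetting transfers commutes with extension by zero, and this forces it to commute with the homology of projective space (§3). The support and purity properties involved are modelled on those that Cisinski–Déglise prove for $DM$ [CD1, §11.4]. The final monadicity step is that of [EKo].

We then identify the ring $\gamma_*\mathbf 1$ fibre by fibre. For this we extend Voevodsky's cancellation argument [V] to henselian pairs (§4); earlier adaptations of it are in [Su, B1]. In §5 we combine this with henselian resolutions, a technique from [E2, App. A], and a codimension argument in the style of [BE].

## 2. K-motives over a base

### 2.1. Definitions

For $U,X\in\mathrm{Sm}_S$, let $\mathcal P(U,X)$ be the additive category of coherent sheaves on $U\times_SX$ whose support is finite over $U$ and whose direct image on $U$ is locally free.

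If $S=\mathrm{Spec}\,\Lambda$ and $X$ is affine, we define $\mathcal P(A,X)$ for every $\Lambda$-algebra $A$. It is the category of $A\otimes_\Lambda\mathcal O(X)$-modules that are finitely generated and projective over $A$.

The underlying groupoids of the categories $\mathcal P(U,X)$ are the mapping spaces of a semiadditive symmetric monoidal $(2,1)$-category $\mathrm{Cor}^K(S)$. Composition is
$$N\circ M=\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*M\otimes\mathrm{pr}_{23}^*N),$$
and the monoidal structure is the external product. Graphs give a functor $\gamma:\mathrm{Sm}_S\to\mathrm{Cor}^K(S)$.

Let $\mathrm{Pre}^K(S)$ be the ∞-category of presheaves of spectra on $\mathrm{Cor}^K(S)$ that take finite sums to products. It is generated by the compact objects
$$h(X):U\longmapsto K^\oplus\mathcal P(U,X),$$
where $K^\oplus$ is group completion under direct sum. Restriction $\gamma_*$ to presheaves on $\mathrm{Sm}_S$ is conservative and preserves limits and colimits.

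Let $DK^{\rm eff}(S)\subset\mathrm{Pre}^K(S)$ consist of the $\mathbb A^1$-invariant Nisnevich sheaves. We write $L$ for motivic localization, with or without transfers. Let $G$ be the reduced summand of the object represented by $(\mathbb G_m,1)$, and put
$$DK(S)=DK^{\rm eff}(S)[G^{-1}],\qquad M(X)=\Sigma^\infty Lh(X).$$
As for $\mathrm{SH}(S)=\mathrm{SH}^{S^1}(S)[G^{-1}]$, this is the ∞-category of $\Omega_G$-spectra [Ro]. The zeroth term of such a spectrum $E$ is denoted $\omega^\infty E$.

These constructions are symmetric monoidal and contravariantly functorial in $S$. For $f:T\to S$ in $\mathrm{Sm}_S$ and $U\in\mathrm{Sm}_T$, we have $\mathcal P_S(U,X)=\mathcal P_T(U,X_T)$. Hence $f^*$ has a left adjoint $f_\sharp$, with $f_\sharp M_T(U)=M_S(U)$.

We obtain an adjunction $\gamma^*:\mathrm{SH}(S)\rightleftarrows DK(S):\gamma_*$, in which $\gamma^*$ is symmetric monoidal and commutes with $f^*$ and $f_\sharp$. Since $\gamma^*$ takes compact generators to compact generators, $\gamma_*$ is conservative and preserves colimits.

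Replacing $\mathcal P(U,X)$ by the groupoid of spans $U\leftarrow Z\to X$, with $Z\to U$ finite locally free, gives $\mathrm{SH}^{\rm flf}(S)$.

**Lemma 2.1.** *On presheaves, $\gamma_*$ commutes with $L$. The same holds for finite flat transfers.*

*Proof.* The functor $\gamma_*$ preserves local objects and colimits. So it suffices to show that it takes the generating motivic equivalences to motivic equivalences.

External product with $\mathbb A^1$, followed by the multiplication $\mathbb A^1\times\mathbb A^1\to\mathbb A^1$, shows that $\gamma_*h(X\times\mathbb A^1)\to\gamma_*h(X)$ is an $\mathbb A^1$-homotopy equivalence.

For Nisnevich squares we look at stalks. Let $O$ be the henselization of a smooth $S$-scheme at a point $u$. A finite $O$-scheme is a disjoint union of local schemes. The stalk of $h(X)$ at $O$ is therefore $\bigoplus_xK^\oplus\mathcal P_x$, where $x$ runs over the closed points of $u\times_SX$. Here $\mathcal P_x$ is the category of $\mathcal O^h_{X_O,x}$-modules that are finite free over $O$.

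Consider a Nisnevich square given by an open $V\subset X$ and an étale map $X'\to X$, and put $V'=V\times_XX'$. The stalk of $h(X)/h(V)$ is the sum over the points $x$ outside $V$, and similarly for $h(X')/h(V')$. These two sets of points correspond bijectively, with isomorphic henselian local rings. So the two stalks agree.

Finite flat spans decompose in the same way. ∎

The functor $\gamma_*$ also commutes with $\Omega_G$ and filtered colimits, hence with spectrification. Thus, naturally in $S$ and $F\in\mathrm{Pre}^K(S)$,
$$\gamma_*\Sigma^\infty LF\simeq\operatorname*{colim}_n\ G^{-n}\otimes\Sigma^\infty L\gamma_*(F\otimes G^n).\tag{2.1}$$
In particular, the commutative algebra $R_S=\gamma_*\mathbf 1\in\mathrm{SH}(S)$ is associated with the prespectrum
$$\mathcal K_n=\gamma_*(G^n),\qquad n\ge0.$$
Here $\mathcal K_n$ is a direct summand of $K^\oplus\mathcal P(-,\mathbb G_m^n)$, and $\mathcal K_0=K^\oplus\mathrm{Vect}$.

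### 2.2. Comparison with the category of Garkusha and Panin

**Lemma 2.2.** *For a perfect field $k$, the category $DK^{\rm eff}_-(k)$ embeds fully faithfully in the homotopy category of $DK^{\rm eff}(k)$, with $M_{\mathbb K}(X)\mapsto Lh(X)$.*

*Proof.* By [GP1, §3], $DK^{\rm eff}_-(k)$ is a full subcategory of the motivic homotopy category of modules over a spectral category $\mathbb K$, and $M_{\mathbb K}(X)$ is the motivic localization of $\mathbb K(-,X)$.

The spectrum $\mathbb K(U,X)$ is the K-theory of an additive category $\mathcal A(U,X)$, that is, its group completion. So $\mathbb K$-modules are the additive presheaves of spectra on the $(2,1)$-category underlying $\mathcal A$.

In the notation of [GP1, §4], $\Phi\mapsto P(\varphi)$ is a fully faithful functor $\mathcal A(U,X)\to\mathcal P(U,X)$. It is compatible with composition through the isomorphisms $\sigma_{12}$ constructed there. Its essential image consists of the sheaves whose underlying bundle is a summand of a trivial bundle. It is therefore an equivalence for affine $U$.

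It follows that the proof of Lemma 2.1 applies to $\mathbb K$-modules, and that restriction from $\mathrm{Pre}^K(k)$ to $\mathbb K$-modules commutes with $L$. On the motivic categories, restriction is thus a conservative right adjoint that preserves colimits. The unit is invertible on representables, since $\mathbb K(-,X)\to h(X)$ is an equivalence on affines. Hence restriction is an equivalence. ∎

### 2.3. The spectrum kgl, and results that we quote

There are symmetric monoidal functors
$$\mathrm{Cor}^{\rm fr}(S)\to\mathrm{Cor}^{\rm fsyn}(S)\to\mathrm{Cor}^{\rm flf}(S)\to\mathrm{Cor}^K(S)$$
on framed, finite syntomic and finite flat correspondences. The last sends a span to the direct image of $\mathcal O_Z$. Also, $\mathrm{SH}^{\rm fr}(S)\simeq\mathrm{SH}(S)$ [H2, Thm. 18].

Restricting the unit $h(S)$ makes $K^\oplus\mathrm{Vect}$ a commutative algebra with framed transfers. As in [HJNTY, §5], put
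$$\mathrm{kgl}_S=\Sigma^\infty_{\rm fr}K^\oplus\mathrm{Vect}.$$
This is an oriented commutative algebra, and it is stable under arbitrary base change by [E2, Prop. A.0.4] and [H2, Lemma 16].

It is the effective cover of $\mathrm{KGL}_S$ over fields [HJNTY, Cor. 5.2] and over Dedekind schemes [B2]. Since the slice filtration on $\mathrm{KGL}$ commutes with base change [BEM, §9.1], the same holds over every base. We use this last fact only to interpret $F^dKH$.

The counit of the adjunction between framed transfers and K-transfers gives a map of commutative algebras
$$c_S:\mathrm{kgl}_S\longrightarrow R_S,$$
natural in $S$. By construction, the composite $\mathcal K_0\to\omega^\infty\mathrm{kgl}_S\to\omega^\infty R_S$ is the canonical map from the zeroth term of the prespectrum $(\mathcal K_n)$.

We use the Morel–Voevodsky localization and purity theorems [MV], Ayoub's theorem recalled in §3, and the following results.

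* **(Q1)** Let $k$ be perfect, and let $F$ be an additive presheaf of connective spectra with framed transfers over $k$. Then $L\Omega_GF\to\Omega_GLF$ is an equivalence. This is [B1, Props. 2.7 and 2.8], applied to the spaces of $F$.
* **(Q2)** For the same $k$ and $F$, the spectrum $\Sigma^\infty_{\rm fr}F$ is effective, and $LF\to\omega^\infty\Sigma^\infty_{\rm fr}F$ is an equivalence [E1, §3.5].
* **(Q3)** A smooth algebraic stack over $\Lambda$ with quasi-affine diagonal, viewed as a functor on $\Lambda$-algebras, is left Kan extended from smooth $\Lambda$-algebras. The stacks $\mathrm{Vect}$ of vector bundles and $\mathrm{FSyn}$ of finite syntomic schemes are of this kind [E2, Prop. A.0.4 and the examples following it].
* **(Q4)** The pullback functors $\mathrm{SH}(S)\to\mathrm{SH}(\kappa(s))$, for $s\in S$, are jointly conservative [BH, Prop. B.3].
* **(Q5)** For a field $\kappa$ of characteristic $p$, pullback is an equivalence $\mathrm{SH}(\kappa)[1/p]\simeq\mathrm{SH}(\kappa^{\rm perf})[1/p]$ [EKh].

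## 3. A criterion for being a category of modules

Suppose given presentably symmetric monoidal stable ∞-categories $D(B)$, contravariantly functorial in $B\in\mathrm{Sm}_S$. Suppose also given a natural symmetric monoidal left adjoint $\gamma^*:\mathrm{SH}(B)\to D(B)$, with right adjoint $\gamma_*$.

**Theorem 3.1.** *Assume the following.*

1. *For smooth $f$, the functor $f^*$ on $D$ has a left adjoint $f_\sharp$, and $f_\sharp\gamma^*\to\gamma^*f_\sharp$ is invertible.*
2. *The functors $\gamma_*$ are conservative and preserve colimits.*
3. *For every open immersion $j$, the exchange map $j_\sharp\gamma_*\to\gamma_*j_\sharp$ is invertible.*

*Then $E\otimes\gamma_*A\to\gamma_*(\gamma^*E\otimes A)$ is invertible for all $E\in\mathrm{SH}(S)$ and $A\in D(S)$. Moreover, $\mathrm{Mod}_{\gamma_*\mathbf 1}(\mathrm{SH}(S))\to D(S)$ is a symmetric monoidal equivalence.*

*Proof.* By (2), the image of $\gamma^*$ generates $D(B)$ under colimits. By (1), smooth base change and the projection formula for $f_\sharp$ therefore pass from $\mathrm{SH}$ to $D$. Taking right adjoints in (1) shows that the exchange map $f^*\gamma_*\to\gamma_*f^*$ is invertible for smooth $f$.

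Let $p:\mathbb P\to S$ be a projective space. Let $q_1,q_2:\mathbb P\times_S\mathbb P\to\mathbb P$ be the projections, $\Delta$ the diagonal, and $u$ the inclusion of its complement. Put $\delta=\mathrm{cofib}(u_\sharp\mathbf 1\to\mathbf 1)$. Base change gives $\Delta^*\delta\simeq\mathbf 1$.

*Step 1. For $A\in D(\mathbb P)$, the unit map*
$$q_1^*A\otimes\delta\longrightarrow\Delta_*\Delta^*(q_1^*A\otimes\delta)=\Delta_*A\tag{3.1}$$
*is invertible.*

It suffices to check this after applying $\gamma_*$. The source of (3.1) is the cofibre of $u_\sharp u^*q_1^*A\to q_1^*A$. By (3) and localization in $\mathrm{SH}$, its image under $\gamma_*$ is $\Delta_*\Delta^*\gamma_*q_1^*A$. So $\gamma_*$ turns (3.1) into $\Delta_*$ applied to the second of the exchange maps
$$\Delta^*q_1^*\gamma_*A\longrightarrow\Delta^*\gamma_*q_1^*A\longrightarrow\gamma_*\Delta^*q_1^*A.$$
The first map is invertible because $q_1$ is smooth. The composite is invertible because $q_1\Delta=\mathrm{id}$. This proves Step 1.

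Consequently, for every $C$, the functor $\Delta^*$ induces an equivalence
$$\mathrm{Map}(C,q_1^*A\otimes\delta)\simeq\mathrm{Map}(\Delta^*C,A).$$
There is thus a unique natural map $\phi_A:q_2^*A\to q_1^*A\otimes\delta$ with $\Delta^*\phi_A=\mathrm{id}_A$. The same construction applies to $\mathrm{SH}$. Uniqueness gives
$$\gamma^*\phi_{A'}=\phi_{\gamma^*A'},\qquad\phi_{p^*E\otimes A}=\mathrm{id}_E\otimes\phi_A.\tag{3.2}$$

*Step 2. A right adjoint of $p^*$.*

By homotopy purity, $\Theta=q_{1\sharp}\delta$ is the Thom object of the tangent bundle of $\mathbb P$, so it is invertible. Consider
$$p^*p_\sharp A\simeq q_{1\sharp}q_2^*A\xrightarrow{\ \phi_A\ }q_{1\sharp}(q_1^*A\otimes\delta)\simeq A\otimes\Theta .$$
Setting $p_!A=p_\sharp(A\otimes\Theta^{-1})$, we obtain $\varepsilon:p^*p_!\to\mathrm{id}$. By (3.2), $\gamma^*$ preserves $\varepsilon$.

Ayoub's theorem says that *in $\mathrm{SH}$, the map $\varepsilon$ exhibits $p_!$ as right adjoint to $p^*$* ([Ay]; see [CD1, §2.4] or [H1, Thm. 6.9]). We claim that the same holds in $D$.

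Let $\eta_{\mathbf 1}:\mathbf 1\to p_!\mathbf 1$ be the unit in $\mathrm{SH}(S)$, or its image in $D(S)$. In either category, define
$$\eta_E=\mathrm{id}_E\otimes\eta_{\mathbf 1}:E\to E\otimes p_!\mathbf 1\simeq p_!p^*E.$$
The second identity in (3.2) gives $\varepsilon_{p^*E}\circ p^*\eta_E=\mathrm{id}$ in both categories. In particular, $\eta$ is the unit of the adjunction in $\mathrm{SH}$.

The other triangle composite, $p_!\varepsilon_A\circ\eta_{p_!A}$, is therefore the identity in $\mathrm{SH}$. In $D$, it is then invertible whenever $A$ lies in the image of $\gamma^*$. Since $p_!$ preserves colimits, it is invertible for every $A$.

Both triangle composites are thus invertible in $D$. Hence $\varepsilon$ induces equivalences $\mathrm{Map}(E,p_!A)\simeq\mathrm{Map}(p^*E,A)$, as claimed.

*Step 3. The exchange map $p_\sharp\gamma_*\to\gamma_*p_\sharp$ is invertible.*

The functor $\gamma_*$ commutes with tensoring by invertible objects coming from $\mathrm{SH}$, so we may replace $p_\sharp$ by $p_!$. For $E\in\mathrm{SH}(S)$, Step 2 gives
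$$\mathrm{Map}(E,p_!\gamma_*A)\to\mathrm{Map}(E,\gamma_*p_!A)\simeq\mathrm{Map}(p^*\gamma^*E,A)\simeq\mathrm{Map}(p^*E,\gamma_*A).$$
Since $\varepsilon$ is natural and preserved by $\gamma^*$, this composite sends $\psi$ to $\varepsilon_{\gamma_*A}\circ p^*\psi$. That map is an equivalence by Ayoub's theorem. So the first arrow is an equivalence.

*Step 4. Conclusion.*

Let $\mathcal C$ be the class of $E\in\mathrm{SH}(S)$ for which the projection map in the statement is invertible for all $A$. It is a localizing subcategory, stable under tensoring with $G^{\pm1}$.

Let $f:V\to S$ be an open subscheme of a projective space. For $E=\Sigma^\infty V_+$, the projection map is
$$f_\sharp f^*\gamma_*A\simeq f_\sharp\gamma_*f^*A\to\gamma_*f_\sharp f^*A.$$
It is invertible by (3) and Step 3. Hence $\Sigma^\infty V_+\in\mathcal C$.

Suppose $X\in\mathrm{Sm}_S$ is closed in such a $V$, with trivial normal bundle of rank $c$. Purity gives $V/(V\setminus X)\simeq\Sigma^{2c,c}X_+$, so $\Sigma^\infty X_+\in\mathcal C$. The same applies to open subschemes of $X$. Every object of $\mathrm{Sm}_S$ has a finite open cover by such schemes $X$. By Mayer–Vietoris, $\mathcal C=\mathrm{SH}(S)$.

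Finally, in the adjunction $\mathrm{Mod}_{\gamma_*\mathbf 1}(\mathrm{SH}(S))\rightleftarrows D(S)$, the left adjoint is symmetric monoidal. The right adjoint is conservative and preserves colimits. The projection formula says that the unit is invertible on free modules, hence on all modules. So the adjunction is an equivalence. ∎

**Proof of Theorem C.** For $DK$ and $\mathrm{SH}^{\rm flf}$, conditions (1) and (2) and formula (2.1) were established in §2.1. For $DM$, the corresponding facts are in [CD1, §§10–11, especially 11.2.16].

We verify (3) for an open immersion $j:V\to B$. It suffices to treat $A=M_V(X)$, with $X\in\mathrm{Sm}_V$. The exchange map is invertible after applying $j^*$. So we need only show that $j_\sharp j^*\to\mathrm{id}$ is invertible on $\gamma_*M_B(X)$.

By (2.1), it suffices to show that $j_\sharp j^*F\to F$ is a Nisnevich equivalence for $F=\gamma_*h_B(X\times\mathbb G_m^n)$. This amounts to the vanishing of the stalk of $F$ at each point $x\in U\in\mathrm{Sm}_B$ that does not lie over $V$.

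In all three theories, a correspondence from $U$ to $X\times\mathbb G_m^n$ has support finite over $U$. The image of this support in $U$ is closed and lies over $V$, so it misses $x$. The correspondence therefore vanishes near $x$. This proves (3).

Theorem 3.1 now applies. For $DM$ over a field, $\gamma_*\mathbf 1$ is Voevodsky's $H\mathbb Z$ by definition. For $\mathrm{SH}^{\rm flf}$ over a perfect field, it is $\mathrm{kgl}$ by [B1, Thm. 4.2]. ∎

## 4. Cancellation for henselian pairs

Let $(C,J)$ be a henselian pair, and let $B$ be the henselization of $C[t^{\pm1}]$ along $J$. Let $M$ be a finitely generated projective $B$-module with an automorphism $\theta$. Call $(M,\theta)$ **$N$-admissible** if
$$(C/J)[t^{\pm1}]\big/\big(\det(t^N-\theta)\big)$$
is finite over $C/J$. This condition is stable under direct sums and under base change of henselian pairs.

**Lemma 4.1.**

1. *If $C/J$ is a finite product of domains, then $(M,\theta)$ is $N$-admissible for all large $N$.*
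2. *If $(M,\theta)$ is $N$-admissible, then $Q=M/(t^N-\theta)M$ is a finitely generated projective $C$-module. Its formation commutes with base change of henselian pairs.*

*Proof.* (1) Work modulo $J$, on one domain factor, where $M$ has constant rank $r$. The unit $\det\theta$ has the form $at^m$, with $a$ a unit of that factor. For large $N$, the Laurent polynomial $\det(t^N-\theta)$ has highest term $t^{Nr}$ and lowest term $\pm at^m$. Both coefficients are units, so the quotient is finite.

(2) The pair $(M,\theta)$ descends to a pair $(M',\theta')$ over an étale $C[t^{\pm1}]$-algebra $B'$ with $B'/JB'=(C/J)[t^{\pm1}]$. Put $d=\det(t^N-\theta')$ and $Q'=\mathrm{coker}(t^N-\theta')$.

The finitely presented $C$-algebra $B'/d$ is finite modulo $J$. By Zariski's main theorem and lifting of idempotents [St, Section 09XD],
$$B'/d=D\times D',\qquad D\text{ finite over }C,\qquad JD'=D'.$$
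Henselizing gives $B/d=D$. Thus $Q$ is the factor $Q'\otimes_{B'}D$ of $Q'$, and it is a finitely presented $C$-module. This description is preserved by base change of henselian pairs.

It remains to prove flatness. A maximal ideal $\mathfrak q$ of $D$ lies over a maximal ideal $\mathfrak m\supset J$ of $C$. By admissibility, $d$ is nonzero in the domain $B'/\mathfrak mB'=\kappa(\mathfrak m)[t^{\pm1}]$. Hence $t^N-\theta'$ is injective on $M'/\mathfrak mM'$. By the fibrewise flatness criterion [EGA, 11.3.7], $Q_{\mathfrak q}=Q'_{\mathfrak q}$ is flat over $C$. ∎

Fix a ring $\Lambda$, a $\Lambda$-algebra $P$, and an ideal $J\subset P$ such that $P/J$ is smooth over a field. For a smooth affine $\mathbb Z$-scheme $Y$, let $P\{Y\}$ be the henselization of $P\otimes\mathcal O(Y)$ along $J$. For a smooth affine $\Lambda$-scheme $X$, put
$$H(Y,X)=\big|K^\oplus\mathcal P(P\{Y\times\Delta^\bullet\},X)\big|,$$
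where $\Delta^\bullet$ is the algebraic cosimplicial simplex. This spectrum is contravariant in $Y$ and covariant in $X$. By the usual prism argument, the restrictions $H(Y\times\mathbb A^1,X)\to H(Y,X)$ at $0$ and $1$ are homotopic.

In $H(Y\times\mathbb G_m,X\times\mathbb G_m)$, write $t$ for the coordinate of the source factor $\mathbb G_m$. The target factor acts on modules by an automorphism, which we call $\theta$.

Let $\iota:\mathbb G_m\to\mathbb G_m$ be the constant map with value $1$. For $\alpha\in\pi_iH(Y,X)$, define $\alpha\otimes\mathrm{id}$ and $\alpha\otimes\iota$ by extending scalars and setting $\theta=t$ and $\theta=1$, respectively. Put
$$\sigma(\alpha)=\alpha\otimes\mathrm{id}-\alpha\otimes\iota.$$
Call a class *reduced* in a source factor $\mathbb G_m$ if $\iota^*$ kills it, and reduced in a target factor if $\iota_*$ kills it. Then $\sigma(\alpha)$ is reduced in both new factors.

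**Lemma 4.2.** *The swap $\tau$ of $\mathbb G_m^2$ acts as $-1$ on classes in $\pi_iH(Y\times\mathbb G_m^2,X)$, or in $\pi_iH(Y,X\times\mathbb G_m^2)$, that are reduced in both factors of $\mathbb G_m^2$.*

*Proof.* The matrix $\mathrm{diag}(b,b^{-1})$ is a product of elementary matrices. So there is $W\in GL_2(\mathbb Z[a^{\pm1},b^{\pm1},\lambda])$ with
$$W|_{\lambda=0}=\mathrm{diag}(a,b),\qquad W|_{\lambda=1}=\mathrm{diag}(ab,1).$$
The commuting pair $(W,abW^{-1})$ is an object of $\mathcal P(\mathbb G_m^2\times\mathbb A^1,\mathbb G_m^2)$. It is a homotopy from $\mathrm{id}\oplus\tau$ to $m_1\oplus m_2$, where $m_1(a,b)=(ab,1)$ and $m_2(a,b)=(1,ab)$.

In the target, substitute the two given commuting automorphisms for $a$ and $b$. This gives $1+\tau_*=m_{1*}+m_{2*}$. The projector onto the reduced classes commutes with $\tau_*$ and kills the right side. So $\tau_*=-1$ on reduced classes.

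In the source, we must check that the homotopy acts on the henselized rings. Absorb $\Delta^m$ into $Y$, and put
$$C=P\{Y\times\mathbb G_m^2\times\mathbb A^1\},\qquad C'=C[x]/(\det(x-W)).$$
The ring $C'$ is finite over $C$, hence henselian along $J$. So the pair of units $(x,ab/x)$ defines a unique homomorphism of $P\{Y\}$-algebras $P\{Y\times\mathbb G_m^2\}\to C'$. Let $C'$ act on $C^2$ by $x\mapsto W$. Then
$$M\longmapsto M\otimes_{P\{Y\times\mathbb G_m^2\}}C^2$$
is an additive functor to $\mathcal P(C,X)$, natural in $Y$. Restricting to $\lambda=0$ and $\lambda=1$ gives $1+\tau^*=m_1^*+m_2^*$. The right side vanishes on reduced classes. ∎

**Proposition 4.3.** *The map $\sigma$ is an isomorphism from $\pi_iH(Y,X)$ onto the subgroup of $\pi_iH(Y\times\mathbb G_m,X\times\mathbb G_m)$ of classes reduced in both new factors.*

*Proof.* For $N\ge2$, define $H_N$ in the same way as $H(Y\times\mathbb G_m,X\times\mathbb G_m)$, but using only the objects that are $N'$-admissible for all $N'\ge N$. By Lemma 4.1(1),
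$$H(Y\times\mathbb G_m,X\times\mathbb G_m)=\operatorname*{colim}_NH_N.$$
By Lemma 4.1(2), the additive functors
$$M\mapsto M/(t^N-1)M,\qquad M\mapsto M/(t^N-\theta)M$$
induce maps $H_N\to H(Y,X)$. Let $\rho_N$ be the first minus the second.

The map $\sigma$ lifts compatibly to each $H_N$. The rings $\mathbb Z[t^{\pm1}]/(t^N-1)$ and $\mathbb Z[t^{\pm1}]/(t^N-t)$ are free of ranks $N$ and $N-1$. Hence $\rho_N(\alpha\otimes\mathrm{id})=\alpha$ and $\rho_N(\alpha\otimes\iota)=0$. Therefore
$$\rho_N\sigma=\mathrm{id}.\tag{4.1}$$

If $\sigma(\alpha)=0$, then its lift vanishes in some $\pi_iH_N$. By (4.1), $\alpha=0$. So $\sigma$ is injective.

Now let $\beta$ be reduced in both new factors, and choose compatible lifts $\beta_N\in\pi_iH_N$ for large $N$. Put $H'=H(Y\times\mathbb G_m^2,X\times\mathbb G_m^2)$. Define $H'_N$ and
$$\rho'_N:H'_N\to H(Y\times\mathbb G_m,X\times\mathbb G_m)$$
using the *first* copy of $\mathbb G_m$ in the source and in the target. Consider the two classes
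$$\xi=\beta_N\otimes(\mathrm{id}-\iota),\qquad\xi'=(\mathrm{id}-\iota)\otimes\beta$$
in $\pi_iH'_N$. The base change assertion of Lemma 4.1 gives $\rho'_N\xi=\sigma(\rho_N\beta_N)$. Formula (4.1) gives $\rho'_N\xi'=\beta$.

In $\pi_iH'$ we have $\xi'=\tau_*\tau^*\xi$, and $\xi$ is reduced in all four factors. By Lemma 4.2, $\xi'=\xi$ in $\pi_iH'$. This equality already holds in $\pi_iH'_N$ for large $N$. Applying $\rho'_N$ gives $\beta=\sigma(\rho_N\beta_N)$. ∎

## 5. The fibres of $R_S$ over perfect fields

**Theorem 5.1.** *For every base $S$ and every morphism $s:\mathrm{Spec}\,k\to S$ with $k$ a perfect field, the map $s^*c_S:s^*\mathrm{kgl}_S\to s^*R_S$ is an equivalence.*

Both spectra commute with restriction to open subschemes, so we may assume $S=\mathrm{Spec}\,\Lambda$. Motivic localization depends only on the values of a presheaf on affine schemes, so we may compute on affine sites.

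For a functor $F$ from smooth $\Lambda$-algebras to spectra, let $\widetilde F$ be its left Kan extension to all $\Lambda$-algebras. It commutes with filtered colimits. For any $f:\mathrm{Spec}\,\Lambda'\to\mathrm{Spec}\,\Lambda$, the presheaf pullback $f^*F$ is the restriction of $\widetilde F$ to smooth $\Lambda'$-algebras.

For affine $X$, the functor $K^\oplus\mathcal P(-,X)$ also commutes with filtered colimits. Therefore
$$\widetilde{\gamma_*h(X)}(A)=K^\oplus\mathcal P(A,X)\qquad\text{if }A\text{ is ind-smooth over }\Lambda.\tag{5.1}$$

**Lemma 5.2.** *Let $P_\bullet\to A$ be a simplicial resolution of a $\Lambda$-algebra $A$. Let $P_m^h$ be the henselization of $P_m$ along $\ker(P_m\to A)$. Then $|\widetilde F(P^h_\bullet)|\to\widetilde F(A)$ is an equivalence.*

*Proof.* Both sides preserve colimits in $F$. So it suffices to show that $V(P^h_\bullet)\to V(A)$ is a trivial Kan fibration for each smooth affine $\Lambda$-scheme $V$.

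Let $T_m$ be the $m$-th matching ring of $P_\bullet$ over $A$. It is a finite limit of quotients of $P_m$, and $P_m\to T_m$ is surjective. Henselization is flat and commutes with quotients. So the matching ring of $P^h_\bullet$ over $A$ is $P_m^h\otimes_{P_m}T_m$.

The matching map of $P^h_\bullet$ is therefore surjective. Its kernel lies in $\ker(P^h_m\to A)$, so it is a henselian ideal. Points of a smooth affine scheme lift along surjections with henselian kernel. Since $V$ preserves limits of rings, this is the required lifting property. ∎

**Lemma 5.3.** *If $F$ is an additive presheaf of spectra with finite syntomic transfers over $\Lambda$, then $s^*F$ agrees on affines with such a presheaf over $k$.*

*Proof.* On the affine sites, we claim that pullback commutes with forgetting finite syntomic transfers. All functors involved preserve colimits, so we may check this on representables.

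The representable on an affine $X$ is the group completion of the stack $\mathrm{FSyn}(-,X)$ of finite syntomic schemes with a map to $X$. This stack is a Weil restriction of $X$ along the universal family over $\mathrm{FSyn}$. So it is smooth and affine over $\mathrm{FSyn}$, and by (Q3) it is left Kan extended from smooth $\Lambda$-algebras.

The Kan extension is computed by sifted colimits, so it commutes with group completion. This proves the claim.

Finally, extend from affine to all smooth $k$-schemes by additive left Kan extension on the categories of correspondences. This does not change the values on affines. ∎

**Proposition 5.4.** *Let $F$ be a direct summand of $h(X)$, with $X$ smooth and affine over $\Lambda$. Then the bonding map*
$$Ls^*\gamma_*F\longrightarrow\Omega_G\,Ls^*\gamma_*(F\otimes G)$$
*is an equivalence.*

*Proof.* We may take $F=h(X)$. Let $A$ be a smooth $k$-algebra, and choose a resolution $P_\bullet\to A$ by polynomial $\Lambda$-algebras.

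For a smooth affine $\mathbb Z$-scheme $Y$, the map $P_\bullet\otimes\mathcal O(Y)\to A\otimes\mathcal O(Y)$ is again a resolution. Its henselizations $P_m\{Y\}$ are ind-smooth over $\Lambda$. By Lemma 5.2 and (5.1),
$$\big|\widetilde{\gamma_*h(X)}\big(A\otimes\mathcal O(Y\times\Delta^\bullet)\big)\big|\simeq\big|[m]\mapsto H_{P_m}(Y,X)\big|,$$
where $H_{P_m}$ is the spectrum of §4 for the surjection $P_m\to A$. The same holds with $X\times\mathbb G_m$ in place of $X$.

The presheaf bonding map extends to a natural transformation on all $\Lambda$-algebras. On ind-smooth algebras it is external product with $\mathrm{id}_G$. Under the displayed equivalences it is therefore induced by the maps $\sigma$.

By Proposition 4.3, the map $s^*\gamma_*F\to\Omega_Gs^*\gamma_*(F\otimes G)$ is thus an $\mathbb A^1$-equivalence on affines. Hence
$$Ls^*\gamma_*F\simeq L\Omega_Gs^*\gamma_*(F\otimes G).$$
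The presheaf $s^*\gamma_*(F\otimes G)$ is connective, and it has framed transfers by Lemma 5.3. By (Q1), we may interchange $L$ and $\Omega_G$. ∎

**Proposition 5.5.** *The spectrum $s^*R_S$ is effective.*

*Proof.* Let $\mathcal E_n\subset\mathrm{SH}^{S^1}(k)$ be the localizing tensor ideal generated by $G^n$. By (2.1), it suffices to show that $Ls^*\mathcal K_n\in\mathcal E_n$ for $n\ge1$.

Call a map $\psi$ of presheaves of spaces on $\mathrm{Sm}_S$ an *$n$-equivalence* if the cofibre of $Ls^*\Sigma^\infty_{S^1}\psi_+$ lies in $\mathcal E_n$. Such maps are stable under colimits and finite products, and they satisfy two-out-of-three.

Let $U\in\mathrm{Sm}_S$, and let $Z\subset\mathbb A^n_U$ be closed and finite over $U$. Then $\mathbb A^n_U\setminus Z\to\mathbb A^n_U$ is an $n$-equivalence. Indeed, since $k$ is perfect, $Z_k$ has a stratification by smooth subschemes of $\mathbb A^n_{U_k}$ of codimension at least $n$, with trivial normal bundles. Homotopy purity applies to each stratum.

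Let $\mathcal X^\circ\subset\mathcal X$ be the presheaves of groupoids underlying $\mathcal P(-,\mathbb A^n\setminus0)\subset\mathcal P(-,\mathbb A^n)$. Let $\mathcal Y\subset\mathcal X\times\mathbb A^n$ consist of the pairs $(M,v)$ such that the graph of $v$ misses $\mathrm{Supp}\,M$.

The base change of $\mathcal Y\subset\mathcal X\times\mathbb A^n$ along a section $M:U\to\mathcal X$ is
$$\mathbb A^n_U\setminus\mathrm{Supp}\,M\subset\mathbb A^n_U.$$
Writing $\mathcal X$ as a colimit of representables, we see that $\mathcal Y\subset\mathcal X\times\mathbb A^n$ is an $n$-equivalence. Translating $M$ by $-v$ identifies this inclusion with $\mathcal X^\circ\times\mathbb A^n\subset\mathcal X\times\mathbb A^n$. So $\mathcal X^\circ\to\mathcal X$ is an $n$-equivalence.

This is a map of commutative monoids. The group completion spectrum of a commutative monoid $\mathcal M$ is $\operatorname{colim}_m\Sigma^{-m}\Sigma^\infty_{S^1}B^m\mathcal M$. Each $B^m\mathcal M$ is naturally a colimit of finite powers of $\mathcal M$. Hence the cofibre of
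$$Ls^*\gamma_*h(\mathbb A^n\setminus0)\longrightarrow Ls^*\gamma_*h(\mathbb A^n)$$
lies in $\mathcal E_n$. By Lemma 2.1 and the motivic equivalence $\mathbb A^n/(\mathbb A^n\setminus0)\simeq\Sigma^nG^n$, this cofibre is $\Sigma^nLs^*\mathcal K_n$. ∎

**Proof of Theorem 5.1.** By Proposition 5.4, the prespectrum $(Ls^*\mathcal K_n)_n$, which represents $s^*R_S$, is an $\Omega_G$-spectrum. So the composite
$$Ls^*\mathcal K_0\longrightarrow\omega^\infty s^*\mathrm{kgl}_S\longrightarrow\omega^\infty s^*R_S$$
is an equivalence.

By (Q3) and base change for $\mathrm{kgl}$, the first arrow is $LK^\oplus\mathrm{Vect}\to\omega^\infty\mathrm{kgl}_k$. It is an equivalence by (Q2). Hence $\omega^\infty(s^*c_S)$ is an equivalence.

The source and target of $s^*c_S$ are effective, by (Q2) and Proposition 5.5. Since $\omega^\infty$ is conservative on effective spectra, $s^*c_S$ is an equivalence. ∎

## 6. Proofs of Theorem A and Corollary B

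**Proof of Theorem A.** The functor is extension of scalars along $c_S:\mathrm{kgl}_S\to R_S$, followed by the equivalence of Theorem C. Let $Q_S$ be the cofibre of $c_S$. We must show that $Q_S$ vanishes after the stated inversion. By (Q4), this can be checked at each point $s\in S$.

Suppose $f:\mathrm{Spec}\,\Lambda'\to\mathrm{Spec}\,\Lambda$ is ind-smooth. Then smooth $\Lambda'$-algebras are ind-smooth over $\Lambda$. By (5.1), $f^*\mathcal K_n\to\mathcal K_n$ is an equivalence on affines. Hence $f^*R_\Lambda\simeq R_{\Lambda'}$, and so $f^*Q_\Lambda\simeq Q_{\Lambda'}$.

Let $s$ be good, with $\Lambda\to\mathcal O_{S,s}$ as in the definition, and let $k$ be the residue field of $\Lambda$. By the preceding paragraph, $Q_S$ and $Q_\Lambda$ have the same pullback to $\mathcal O_{S,s}$. So $s^*Q_S$ is the pullback of $Q_\Lambda$ along
$$\mathrm{Spec}\,\kappa(s)\to\mathrm{Spec}\,k\to\mathrm{Spec}\,\Lambda.$$
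It vanishes by Theorem 5.1.

If $s$ is not good, then $\kappa(s)$ has characteristic $p>0$. By Theorem 5.1, $s^*Q_S$ vanishes over $\kappa(s)^{\rm perf}$. By (Q5), $s^*Q_S[1/p]=0$. ∎

**Proof of Corollary B.** The first isomorphism follows from Theorem A and the free–forgetful adjunction for modules.

For the second, let $j:Y\to\bar Y$ be the inclusion and $\bar f:\bar Y\to S$ the structure map. Purity for the smooth map $\bar fj$ in $\mathrm{SH}$ [CD1, §2.4], together with the orientation of $\mathrm{kgl}$, gives
$$\mathrm{kgl}_S\otimes\Sigma^\infty Y_+\simeq\bar f_*\,j_\sharp\,\Sigma^{2d,d}\mathrm{kgl}_Y.$$
Apply the localization sequence for $Y\subset\bar Y\supset\partial Y$, use base change for $\mathrm{kgl}$, and evaluate on $X$.

Finally, let $S=\mathrm{Spec}\,k$ with $k$ perfect. Proposition 5.4 with $s=\mathrm{id}$, together with Lemma 2.1, shows that $F\to\Omega_G(F\otimes G)$ is invertible in $DK^{\rm eff}(k)$ for $F=Lh(X)$ with $X$ affine. These objects generate, and both sides preserve colimits. So the map is invertible for every $F$, and $\Sigma^\infty:DK^{\rm eff}(k)\to DK(k)$ is fully faithful. Lemma 2.2 completes the proof. ∎
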